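\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\ve}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]

\title[The Ten Martini Problem beyond type I]{The Ten Martini Problem for even potentials of type II and for reflection positive potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the difference Schr\"odinger operator with the potential
$2\lambda_1\cos 2\pi x+2\lambda_2\cos4\pi x$ has Cantor spectrum for every
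irrational frequency and every $(\lambda_1,\lambda_2)\ne(0,0)$. The same holds
for all even analytic potentials of $T$-acceleration at most two, and for all
nonzero multiples of $\varphi(\cos2\pi x)$ with $\varphi$ operator convex and
not rational. The proofs rest on an exact formula that expresses four
perturbation determinants of the Aubry dual operator through those of the
operator itself.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the quasiperiodic operator in $l^2(\Z)$
\begin{equation}\label{op:H}
(H_\theta u)(n)=u(n+1)+u(n-1)+v(\theta+hn)\,u(n).
\end{equation}
The frequency $h$ is irrational and $\theta$ is real. The potential
$v(x)=\sum_k \hat v_k e^{2\pi ikx}$ is real, even and nonconstant, and
$\sum_k|\hat v_k|<\infty$. The operator describes an electron on a square
lattice in a magnetic field, $\hat v_k$ being the amplitude of a jump of length
$k$ along one of the axes. For $v=2\lambda\cos2\pi x$ it is the almost Mathieu
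operator. We denote its spectrum, which does not depend on $\theta$, by
$\Sigma$, and its Lyapunov exponent by $L(E)$.

The Ten Martini Problem was to show that the almost Mathieu spectrum is a Cantor
set for \emph{all} $\lambda\ne0$ and \emph{all} irrational $h$. It was settled by
A.~Avila and S.~Jitomirskaya~\cite{AJ}, following, among other works,
\cite{HS,CEY,La,Pu,AK}. Finer information on the gaps came later. All of them are
open~\cite{AYZ,BF}. For small $\lambda$, A.~Fedotov~\cite{Fe} located a series of
gaps and bounded their lengths from below, as a step towards a constructive
description of the Cantor set. These works use the special form of the cosine.
One would like to know which other potentials give a Cantor spectrum with no
exceptional frequency and no exceptional coupling.

Analyticity is not enough: Argentieri and Avila have announced small analytic
potentials whose spectra contain intervals, see the introduction
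of~\cite{GJY3}. The best positive results are due to L.~Ge, S.~Jitomirskaya and
J.~You. For analytic $v$ and every irrational $h$, they excluded intervals of
spectrum on which $L>0$~\cite{GJY3}; for almost every $h$ this was known
from~\cite{GS}. They also excluded intervals at the energies of type~I, where an
integer called the $T$-acceleration equals one~\cite{GJY1,GJY2}.

These results say nothing about the energies with $L=0$ that are not of type~I.
Such energies occur already for the potential with two harmonics, studied by
physicists since~\cite{SE}. The difficulty is the following. In type~I, the Aubry
dual equation behaves like an equation of the second order, and so cannot have
two decaying solutions. This is the argument of J.~Puig~\cite{Pu}. With two
harmonics, the dual equation has order four, it can have two decaying solutions,
and gaps do close.

Here we solve the Ten Martini Problem for two harmonics, for all even potentials
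of type~II, and for an infinite-dimensional cone of potentials on which no
condition of type is imposed. We use neither reducibility nor estimates of small
denominators. Instead, we compare the even and the odd parts of the dual operator
at the four phases where it is symmetric. An interval of spectrum forces the
corresponding spectral shift to take an extreme value, and this is possible only
in a gap.

Throughout, $\C_+$ is the open upper half-plane, $\ve=\im E$, and a prime stands
for the derivative in $E$. The letter $C$ is used for various positive constants.
The pairing $\langle u,w\rangle=\sum_n u(n)w(n)$ is bilinear. If $u$ and $w$ are
rows of sequences, then $\langle u,w\rangle$ is the matrix with the entries
$\langle u_i,w_j\rangle$.

\section{Main results}
\subsection{Reflection determinants}
\subsubsection{}
For $a\in\{0,1\}$, let $\LL_a=\Z+a/2$, let $\LL_a^+$ be the set of its positive
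elements, and let $(Ru)(n)=u(-n)$. Let $T$ be a bounded operator in $l^2(\LL_a)$
that has a real symmetric matrix and commutes with $R$. We define three
operators in $l^2(\LL_a^+)$ by
\begin{equation*}
K(n,m)=T(n,-m),\qquad T_\pm(n,m)=T(n,m)\pm T(n,-m).
\end{equation*}
So $T_-$ is the odd part of $T$. The operator $T_+$ is its even part, with the
site $0$ deleted if $a=0$. If $K$ is of trace class, we put, for $E\notin\R$,
\begin{equation}\label{def:Delta}
D(E)=\det\big(1-2K(T_+-E)^{-1}\big),\qquad
\Delta(E)=\begin{cases} g(E)D(E), & a=0,\\ D(E), & a=1,\end{cases}
\end{equation}
where $g(E)=\langle\delta_0,(T-E)^{-1}\delta_0\rangle$. Formally, $\Delta$ is the
ratio of the characteristic determinants of the odd and the even parts of $T$.
In $\C_+$ we fix the logarithms by the conditions $\ln D\to0$ as $E\to i\infty$
and $0<\arg g<\pi$.

\subsubsection{}
We let the operator~\eqref{op:H} and its Aubry dual
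\begin{equation*}
(\hat H_\theta u)(n)=\sum_k\hat v_k\,u(n+k)+2\cos2\pi(\theta+hn)\,u(n)
\end{equation*}
act in $l^2(\LL_a)$. For $\theta=b/2$, $b\in\{0,1\}$, both commute with $R$. We
then denote them by $H_{ab}$ and $\hat H_{ab}$, and their
determinants~\eqref{def:Delta} by $\Delta_{ab}$ and $\hat\Delta_{ab}$. For
$\hat H_{ab}$, the operator $K$ is the Hankel matrix
\begin{equation*}
K_a=(\hat v_{n+m})_{n,m\in\LL_a^+}.
\end{equation*}
It is of trace class if $v$ is analytic, and also if it is semidefinite.

\begin{theorem}\label{th:dual}
If $K_a$ is of trace class, then in $\C_+$
\begin{equation}\label{eq:dual}
\ln\hat\Delta_{ab}=\frac12\sum_{p,q\in\{0,1\}}(-1)^{aq+bp}\,\ln\Delta_{pq}.
\end{equation}
\end{theorem}

\begin{theorem}\label{th:arg}
Suppose in addition that $L=0$ almost everywhere on an open interval $J$. Then
$\ln\hat\Delta_{ab}$ continues holomorphically from $\C_+$ across $J$. On $J$,
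its imaginary part equals $\pi$ if $(a,b)=(0,1)$, and equals $0$ otherwise.
\end{theorem}

The logarithmic derivatives of the determinants are values of the four twisted
traces on the rotation algebra. These traces and their behavior under the
Fourier automorphism are known in $K$-theory, see~\cite{W1,W2}. The arguments of
the determinants are Krein's spectral shift functions, whose value on absolutely
continuous spectrum was exploited in~\cite{GeS}. We have not seen
formula~\eqref{eq:dual} used to open gaps. Applying Kotani's theory to a
hypothetical interval of spectrum is an idea from~\cite{AJ}.

\subsection{Cantor spectrum}
\subsubsection{}
We begin with the simplest case.

\begin{theorem}\label{th:two}
Let $v(x)=2\lambda_1\cos2\pi x+2\lambda_2\cos4\pi x$, where $\lambda_1,\lambda_2$
are real and not both zero. Then $\Sigma$ is a Cantor set for every irrational
$h$.
\end{theorem}

One cannot add that all the gaps are open. For $\lambda_1=0$, all the gaps with
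odd labels are closed.

\subsubsection{}
Let $v$ be analytic. For $y>0$ smaller than the half-width of its strip of
analyticity, let $L(E,y)$ be the Lyapunov exponent for the potential
$v(\cdot+iy)$. This function of $y$ is convex and piecewise linear, and its
slopes are integer multiples of $2\pi$. For $E\in\Sigma$, the
\emph{$T$-acceleration} $\bar\omega(E)$ is the smallest positive slope divided by
$2\pi$. We put $\bar\omega(E)=\infty$ if there is no positive slope. Types I and
II mean $\bar\omega=1$ and $\bar\omega=2$.

\begin{theorem}\label{th:II}
Let $v$ be even and analytic, and let $h$ be irrational. If $E\in\Sigma$ and
$\bar\omega(E)\le2$, then $E$ is not an interior point of $\Sigma$. In
particular, if $\bar\omega\le2$ on $\Sigma$, then $\Sigma$ is a Cantor set.
\end{theorem}

The hypothesis can be checked without any information on $h$.

\begin{Cor}\label{cor:II}
Let $v$ be even and analytic in a neighborhood of the strip $|\im x|\le y$.
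Suppose that the closed curve $x\mapsto v(x+iy)$, $0\le x\le1$, stays at a
distance greater than $2$ from the segment $[\min v-2,\max v+2]$ and winds around
it once or twice. Then $\Sigma$ is a Cantor set for every irrational $h$.
\end{Cor}

This condition is open, and the potentials of Theorem~\ref{th:two} satisfy it for
large $y$. So Theorem~\ref{th:two} is stable under even perturbations that are
small in a sufficiently wide strip, uniformly in $h$.

\subsubsection{}
The next theorem makes no assumption on the slopes. We call $K_a$
\emph{definite} if one of the operators $\pm K_a$ is nonnegative and injective.
For the dual operator, this is a strict form of reflection
positivity~\cite{FILS}.

\begin{theorem}\label{th:RP}
Let $h$ be irrational, and let $K_0$ or $K_1$ be definite. Then there is no
interval on which $L=0$ almost everywhere. If, moreover, $v$ is analytic, then
$\Sigma$ is a Cantor set.
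\end{theorem}

The hypothesis survives multiplication of $v$ by any real $\lambda\ne0$. The
matrix $K_a$ is definite if
\begin{equation}\label{eq:moments}
\hat v_k=\int t^{\,k-2+a}\,d\mu(t),\qquad k\ge2-a,
\end{equation}
where $\mu$ is a positive measure on $(-1,1)$ whose support has an accumulation
point in $(-1,1)$. Indeed, its quadratic form is then the integral of the squared
modulus of a power series. Here are two families of examples.

First, let $v(x)=\varphi(\cos2\pi x)$, where $\varphi$ is operator convex on
$(-r,r)$, $r>1$, and is not a rational function. By \cite[Section V.4]{Bh},
\begin{equation*}
\varphi(c)=\varphi(0)+\varphi'(0)c+\int_{|s|\le1/r}\frac{c^2}{1-sc}\,d\nu(s),
\end{equation*}
where $\nu\ge0$ has infinite support. For $s=2t/(1+t^2)$, $c=\cos2\pi x$ and
$k\ge2$, the $k$-th Fourier coefficient of the integrand equals
$(1+t^2)^3t^{k-2}/(4-4t^2)$. This gives~\eqref{eq:moments} with $a=0$. Thus
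$\Sigma$ is a Cantor set for
\begin{equation*}
v=\lambda\ln(1-\beta\cos2\pi x)\quad\text{and}\quad
v=\lambda(1-\beta\cos2\pi x)^{\gamma},
\end{equation*}
for all $\lambda\ne0$, $0<\beta<1$, noninteger $\gamma\in(-1,2)$ and irrational
$h$.

Second, one can take $\hat v_k=\lambda e^{-\varkappa|k|}|k|^{-s}$, $k\ne0$, with
$\varkappa,s>0$. The first statement of Theorem~\ref{th:RP} also covers the
nonanalytic case $\varkappa=0$, $s>1$.

\subsection{Other potentials}
In Theorems~\ref{th:two}--\ref{th:RP}, the part of the spectrum where $L>0$ is
covered by~\cite{GJY3}, and we use that result. Our contribution is the part
where $L=0$.

It is natural to expect Cantor spectrum for every nonconstant trigonometric
polynomial, and we do not prove this. Evenness is needed to define the
determinants. The bound $\bar\omega\le2$ is needed because a real symmetric
matrix of size two with positive determinant is definite, and a larger one need
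not be. Our method also gives no lower bounds for the lengths of the gaps.

\subsection{The plan of the paper}
In section~\ref{sec:RP} we deduce Theorems~\ref{th:two} and~\ref{th:RP} from
Theorem~\ref{th:arg}. Section~\ref{sec:II} contains the proofs of
Theorem~\ref{th:II} and Corollary~\ref{cor:II}. Theorems~\ref{th:dual}
and~\ref{th:arg} are proved in section~\ref{sec:dual}, which is independent of
the two sections before it. The known results that we use are stated in
section~\ref{sec:known}.

\section{Semidefinite Hankel matrices and spectral results}\label{sec:RP}
\subsection{Intervals in the spectrum}\label{ss:intervals}
The set $\Sigma$ is compact and has no isolated points. If $v$ is analytic, then
$L=0$ on every open interval contained in $\Sigma$, see section~\ref{ss:GJY}. So,
for all the theorems on Cantor spectrum, it suffices to exclude an open interval
$J$ on which $L=0$ almost everywhere. Such an interval lies in $\Sigma$.

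Let $T=\hat H_{ab}$, and let $K_a$ be of trace class. The operators $T_+$, $T_-$
and the even part of $T$ have the same essential spectrum. It is therefore the
essential spectrum of $T$, which is $\Sigma$. Hence
\begin{equation}\label{eq:ess}
J\ \text{ lies in the spectrum of } T_+ \text{ and in that of the even part of } T.
\end{equation}
We will contradict~\eqref{eq:ess} by means of two standard facts. First, let a
function be holomorphic and nonzero above $J$, and let a continuous branch of its
argument tend to $0$ or to $\pi$ at every point of $J$. By the reflection
principle for its logarithm, the function continues holomorphically across $J$
and is real and nonzero there. Second, if the Stieltjes transform of a positive
measure continues across $J$ and is real there, then the measure vanishes on $J$.

\subsection{Proof of Theorems~\ref{th:two} and~\ref{th:RP}}
Both theorems follow from

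\begin{Pro}\label{pro:RP}
Let $K_a$ be semidefinite, and let $J$ be as above. Then there is $b\in\{0,1\}$
such that, for $T=\hat H_{ab}$, the spectral projection $P_J$ of $T_+$
annihilates the range of $K_a$. If $a=0$, it also annihilates the vector
$\hat v_+=(\hat v_n)_{n\ge1}$.
\end{Pro}

We first derive the theorems. If $K_a$ is definite, its range is dense. So
$P_J=0$, contrary to~\eqref{eq:ess}. This proves Theorem~\ref{th:RP}.

In the case of Theorem~\ref{th:two}, take $a=0$. Then
$K_0=\lambda_2\langle\delta_1,\cdot\,\rangle\delta_1$ is semidefinite, and
$\hat v_+=\lambda_1\delta_1+\lambda_2\delta_2$. If $\lambda_2\ne0$, then $P_J$
annihilates $\delta_1$ and $\delta_2$. These two vectors form a cyclic set for
$T_+$, since $T_+$ is a five-diagonal matrix with $\lambda_2$ on the outer
diagonals. If $\lambda_2=0$, then $P_J$ annihilates the cyclic vector $\delta_1$
of the Jacobi matrix $T_+$. In both cases $P_J=0$, and Theorem~\ref{th:two} is
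proved.\qed

\begin{proof}[Proof of Proposition~\ref{pro:RP}]
Write $2K_a=\sigma Q^2$ with $Q\ge0$ and $\sigma=\pm1$. Let $w=Q\zeta$, where
$\zeta$ is a real unit vector. The operator $Q^2-\langle w,\cdot\,\rangle w$ is
nonnegative and of trace class. So we can pass from $T_+$ to $T_-=T_+-2K_a$ by a
sequence of rank one perturbations of the same sign, the first of them being
$-\sigma\langle w,\cdot\,\rangle w$. Accordingly, $D$ is a convergent product of
rank one perturbation determinants. In $\C_+$, the argument of each factor lies
in $-\sigma[0,\pi)$. The first factor is
\begin{equation*}
D_w(E)=1-\sigma\langle w,(T_+-E)^{-1}w\rangle .
\end{equation*}
Therefore
\begin{equation}\label{eq:argD}
0\le-\sigma\arg D_w\le-\sigma\arg D,\qquad E\in\C_+.
\end{equation}

We claim that $\arg D\to0$ on $J$ for a suitable $b$. If $a=1$, this is
Theorem~\ref{th:arg}. Let $a=0$, so that $\arg\hat\Delta_{0b}=\arg g+\arg D$ with
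$0<\arg g<\pi$. If $\sigma=1$, we take $b=1$. Then $\arg D\le0$ and the sum tends
to $\pi$, so $\arg g\to\pi$ and $\arg D\to0$. If $\sigma=-1$, we take $b=0$. Then
both terms are nonnegative and their sum tends to $0$.

By~\eqref{eq:argD}, $D_w$ continues across $J$ and is real there. So $P_Jw=0$,
and $P_J$ annihilates the range of $Q$, which contains that of $K_a$. If $a=0$,
then also
\begin{equation*}
1/g(E)=T(0,0)-E-2\langle\hat v_+,(T_+-E)^{-1}\hat v_+\rangle
\end{equation*}
continues across $J$ and is real there. So $P_J\hat v_+=0$.
\end{proof}

\begin{Rem}
For the almost Mathieu operator with $0<\lambda\le1$, one has $L=0$ on
$\Sigma$~\cite{BJ}, and the case $\lambda>1$ follows by duality. So this section
and section~\ref{sec:dual} give a short proof of the theorem of~\cite{AJ} that
does not need~\cite{GJY3}.
\end{Rem}

\section{Energies of type II}\label{sec:II}
Here $K_a$ need not be semidefinite. We reduce the problem to a matrix of size
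$\bar\omega$, built from the slowly growing solutions of the dual equation. The
space of these solutions is the dual center of Ge and Jitomirskaya,
see~\cite{GJY3} and the references there. We construct it directly, in the form
that we need.

\subsection{Weighted spaces}
Suppose that $E_0$ is an interior point of $\Sigma$ and that
$\omega=\bar\omega(E_0)\le2$. By section~\ref{ss:intervals}, $L=0$ near $E_0$.
Choose $y>0$ such that $L(E_0,\cdot)$ is affine with slope $2\pi\omega$ near $y$,
and put $\eta=2\pi y$. Then $L(E_0,y)>0$, and $\hat v_k=O(e^{-\eta_1|k|})$ for
some $\eta_1>\eta$. On the lattice $\LL_a$, let
\begin{equation*}
X_{\pm\eta}=\{u:\ e^{\pm\eta n}u(n)\in l^2\},\qquad
X=X_\eta+X_{-\eta},\qquad X^\circ=X_\eta\cap X_{-\eta}.
\end{equation*}
In section~\ref{ss:weights} we prove

\begin{lemma}\label{le:weights}
There is a disc $\mathcal D$ centered at $E_0$ such that $\hat H_\theta-E$ has a
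bounded inverse $G_\eta$ in $X_\eta$ for all $E\in\mathcal D$, $\theta\in\R$ and
$a\in\{0,1\}$.
\end{lemma}

The inverse is holomorphic in $E$ and continuous in $\theta$. We shrink
$\mathcal D$ when necessary and put $J=\mathcal D\cap\R$. A holomorphic function
on $\mathcal D$ is called \emph{real} if it is real on $J$.

Let $v^{(N)}$ be the partial sums of the Fourier series of $v$. They converge to
$v$ in a strip wider than $|\im x|\le y$. So, for large $N$, the lemma holds for
$v^{(N)}$ in the same disc, and the inverses converge in norm. By
section~\ref{ss:Avila}, the slope at $(E_0,y)$ for $v^{(N)}$ is again
$2\pi\omega$.

\subsection{The central matrix}
\subsubsection{Central solutions}
Fix $a$ and $b$. Let $T=\hat H_{ab}$, and let $G=(T-E)^{-1}$ be its resolvent in
$l^2$. The operator $G_{-\eta}=RG_\eta R$ inverts $T-E$ in $X_{-\eta}$ and is the
transpose of $G_\eta$. Let $\Gamma$ be the multiplication by ${\rm sign}\,n$,
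with ${\rm sign}\,0=0$, and let
\begin{equation*}
A=\tfrac12(T\Gamma-\Gamma T),\qquad \{u,w\}=\langle u,Aw\rangle .
\end{equation*}
The matrix $A$ is real and antisymmetric, it does not depend on $b$, and
$RAR=-A$. Its entries are $O(e^{-\eta_1(|n|+|m|)})$, so $A:X\to X^\circ$ is
compact. For odd sequences $u$ and $w$, the sequence $Aw$ is even, and
\begin{equation}\label{eq:AK}
Aw=K_aw\ \text{ on }\LL_a^+,\qquad
\langle Au,\Gamma w\rangle=2\sum_{n,m>0}\hat v_{n+m}u(n)w(m).
\end{equation}

Let $\mathcal K$ be the space of the solutions $u\in X$ of $Tu=Eu$. For
$u\in\mathcal K$, one has $(T-E)\frac{1\pm\Gamma}2u=\pm Au$ and
$\frac{1\pm\Gamma}2u\in X_{\mp\eta}$. Hence
\begin{equation*}
u=\Pi u,\qquad\text{where}\quad \Pi=(G_{-\eta}-G_\eta)A.
\end{equation*}
Conversely, $G_{-\eta}-G_\eta$ maps $X^\circ$ into $\mathcal K$. Thus $\Pi$ is a
compact projection of $X$ onto $\mathcal K$. It is holomorphic and real, and it
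commutes with $R$.

The form $\{\cdot,\cdot\}$ is nondegenerate on $\mathcal K$, because
$\{(G_{-\eta}-G_\eta)\delta_n,w\}=-w(n)$ for $w\in\mathcal K$. It vanishes on
pairs of the same parity. So the even and the odd parts of $\mathcal K$ are dual
to each other and have the same dimension $r$. We choose real holomorphic bases
$e=(e_1,\dots,e_r)$ and $o=(o_1,\dots,o_r)$ of these parts such that
\begin{equation}\label{eq:gauge}
\langle Ao,e\rangle=I,\qquad \langle Ao',e\rangle=0 .
\end{equation}
To get them, apply $\Pi(E)$ to real bases at $E_0$. Then replace $o$ with $oM$,
where the matrix $M$ solves the linear differential equation that expresses the
second condition, and take for $e$ the dual basis. The same construction for
$v^{(N)}$ gives the same $r$, and bases that converge to $e$ and $o$.

\subsubsection{Definition and properties of the matrix}
For $E\notin\R$, the entries of $2GAo-\Gamma o$ are even elements of
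$\mathcal K$. So there is an $r\times r$ matrix $f=f_{ab}(E)$ such that
\begin{equation}\label{def:f}
2GAo-\Gamma o=ef,\qquad f=\langle Ao,\,2GAo-\Gamma o\rangle .
\end{equation}
It is symmetric by~\eqref{eq:AK}, it is holomorphic in $\mathcal D\setminus\R$,
and $f(\bar E)=\overline{f(E)}$. Note that $o+ef$ coincides with $2GAo$ for
$n\ge0$. So it is square summable at $+\infty$.

\begin{lemma}\label{le:f}
{\rm (i)} For $E\in\mathcal D\cap\C_+$ and $\xi\in\C^r$,
\begin{equation}\label{eq:Herglotz}
\im(\bar\xi^{\,t}f\xi)\ge C^{-1}\ve\,(|\xi|^2+|f\xi|^2).
\end{equation}
The disc and the constant can be taken the same for $v$ and for $v^{(N)}$ with
large $N$.

{\rm (ii)} If $f$ continues holomorphically to $\mathcal D$, then the even part
of $T$ has no spectrum in $J$.
\end{lemma}
\begin{proof}
(i) Let $w=GAo\,\xi$. Then
$\im\langle\overline{Ao\,\xi},w\rangle=\ve\|w\|_{l^2}^2$ and
$2w=ef\xi+\Gamma o\,\xi$. The number
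$\langle\overline{Ao\,\xi},\Gamma o\,\xi\rangle$ is real by~\eqref{eq:AK}. As
$\overline{o(E)}=o(\bar E)=o-2i\ve o'+O(\ve^2)$, conditions~\eqref{eq:gauge} give
$\langle A\bar o,e\rangle=I+O(\ve^2)$. Therefore
\begin{equation}\label{eq:Imf}
\im(\bar\xi^{\,t}f\xi)=2\ve\|w\|_{l^2}^2+O(\ve^2)\,|\xi|\,|f\xi|.
\end{equation}
The entries of $e$ and $\Gamma o$ are linearly independent. Indeed, if
$e\xi_1+\Gamma o\,\xi_2=0$, then the solution $e\xi_1+o\,\xi_2$ vanishes for
$n\ge0$. It thus belongs to $X_\eta$ and is zero. By continuity in $E$ and $v$,
we get $\|w\|_{l^2}\ge C^{-1}(|\xi|+|f\xi|)$. So the first term
in~\eqref{eq:Imf} dominates if the disc is small.

(ii) Let $\phi$ be real, even and finitely supported, and let $E\notin\R$. The
sequence $G\phi-G_\eta\phi$ belongs to $\mathcal K$ and is square summable at
$+\infty$. Let $o\,\xi$ be its odd part. Subtracting $(o+ef)\xi$, we obtain an
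even solution in $l^2$, which must be zero. Thus
\begin{equation*}
\langle\phi,G\phi\rangle=\langle\phi,G_\eta\phi\rangle+\langle\phi,e\rangle f\xi .
\end{equation*}
Since $G\phi$ is even, $o\,\xi=-\frac12(1-R)G_\eta\phi$. So $\xi$ is holomorphic
and real on the whole of $\mathcal D$. If $f$ continues to $\mathcal D$, then it
is real, and the spectral measure of $\phi$ vanishes on $J$. Such $\phi$ span a
dense subspace of the even sequences.
\end{proof}

The link with the determinants is given by

\begin{Pro}\label{pro:kappa}
For all $a$ and $b$, one has $r=\omega$, and the ratio
$\kappa_{ab}=\hat\Delta_{ab}/\det f_{ab}$ continues to a real holomorphic
function without zeros on $\mathcal D$. Moreover,
$\kappa_{00}\kappa_{01}\kappa_{10}\kappa_{11}>0$ on $J$.
\end{Pro}

We postpone its proof to sections~\ref{ss:poly} and~\ref{ss:limit}.

\subsection{Proof of Theorem~\ref{th:II}}
By Theorem~\ref{th:arg} and Proposition~\ref{pro:kappa}, the four functions
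$\det f_{ab}$ continue across $J$ and are real and nonzero there. Exactly one of
the $\hat\Delta_{ab}$ is negative on $J$. So
\begin{equation}\label{eq:parity}
\prod_{a,b}\det f_{ab}<0\quad\text{on }J.
\end{equation}
If $\omega=1$, then each $f_{ab}$ continues to $\mathcal D$.

Let $\omega=2$. By~\eqref{eq:parity}, the four determinants are not all negative.
Choose $(a,b)$ such that $\det f>0$ on $J$, and write
\begin{equation*}
\det f=f_{11}\cdot\frac1{(f^{-1})_{22}},
\end{equation*}
where the indices now refer to the matrix entries. By~\eqref{eq:Herglotz}, both
factors belong to $\C_+$ when $E$ does. The sum of their arguments is a
continuous branch of $\arg\det f$ with values in $(0,2\pi)$. So it tends either
to $0$ on the whole of $J$, or to $2\pi$ on the whole of $J$. Then $\arg f_{11}$
tends to $0$ or to $\pi$, respectively. Hence $f_{11}$ continues across $J$ and
is real there. The same applies after any constant real change of basis. So
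$\xi^tf\xi$ continues to $\mathcal D$ for every real $\xi$, and so does $f$.

In both cases, Lemma~\ref{le:f}(ii) contradicts~\eqref{eq:ess}.\qed

\subsection{Proof of Proposition~\ref{pro:kappa} for trigonometric polynomials}
\label{ss:poly}
Let $v$ have degree $d$. Here we use only Lemma~\ref{le:weights} and the value of
the slope, and not the assumption that $L=0$. So the result applies to $v^{(N)}$.

\smallskip
\noindent{\bf 1. Rapidly decaying solutions.}
For any real $\theta$, the equation $\hat H_\theta u=Eu$ has a $2d$-dimensional
space of solutions. On this space, the form $\{\cdot,\cdot\}$ does not change if
$\Gamma$ is altered at finitely many sites. Take $\Gamma$ with a single jump. The
form is then given by two triangular blocks with $\pm\hat v_d$ on the diagonal,
so it is nondegenerate.

Let $\mathcal S_\theta$ and $\mathcal U_\theta$ consist of the solutions for
which $e^{\eta n}u(n)$ is square summable at $+\infty$ and at $-\infty$,
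respectively. By Lemma~\ref{le:weights}, the solution space is their direct sum.
The projection onto $\mathcal U_\theta$ is
$u\mapsto\frac{1+\Gamma}2u-G_\eta Au$. So both spaces depend holomorphically on
$E$ and continuously on $\theta$, and are real for real $E$.

By formula~\eqref{eq:Jensen}, at $E_0$ exactly $d-\omega$ Lyapunov exponents of
the dual equation are smaller than $-\eta$, and none equals $-\eta$. By the
Oseledets theorem and continuity,
\begin{equation*}
\dim\mathcal S_\theta=d-\omega\qquad\text{for all }\theta\text{ and }E .
\end{equation*}
Moving the jump of $\Gamma$ to $+\infty$, we see that $\{\cdot,\cdot\}$ vanishes
on $\mathcal S_\theta$. Moving it to $-\infty$, we see that $\mathcal U_\theta$
is orthogonal to $R\mathcal S_{-\theta}$. By counting dimensions,
$\mathcal U_\theta$ is the whole orthogonal complement of $R\mathcal S_{-\theta}$.
Hence the pairing
\begin{equation*}
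B_\theta(u,w)=-\{u,Rw\},\qquad u\in\mathcal S_\theta,\quad w\in\mathcal S_{-\theta},
\end{equation*}
is nondegenerate.

For $\theta=b/2$, it is a symmetric form on $\mathcal S=\mathcal S_\theta$.
Moreover, $\mathcal K=\mathcal U_\theta\cap R\,\mathcal U_\theta$ is the
orthogonal complement of $\mathcal S\oplus R\mathcal S$. This gives
$\dim\mathcal K=2\omega$, that is, $r=\omega$.

\smallskip
\noindent{\bf 2. A sign rule.}
Let $E=E_0$, and let $s_{ab}$ be the sign of the determinant of $B_{b/2}$ on the
lattice $\LL_a$, in any real basis. We claim that
\begin{equation}\label{eq:signs}
s_{00}\,s_{01}\,s_{10}\,s_{11}=1 .
\end{equation}
Choose real bases of $\mathcal S_\theta$ that are continuous in
$\theta\in[-1/2,1/2]$. The determinant of $B_\theta$ in these bases does not
vanish. At $\theta=0$ its sign is $s_{a0}$. At $\theta=1/2$ its sign is $s_{a1}$
times the sign of the determinant of the transition between the bases at
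$\pm1/2$. So $s_{a0}s_{a1}$ equals $1$ if the real bundle $\mathcal S_\theta$
over $\R/\Z$ is orientable, and $-1$ otherwise. The bundles for $a=0$ and $a=1$
differ by the shift of $\theta$ by $h/2$. So this product is the same for both
values of $a$, which proves~\eqref{eq:signs}.

\smallskip
\noindent{\bf 3. The determinant.}
Fix $a$ and $b$. Let $\mathcal E$ be the $d$-dimensional space of the even
sequences supported in $|n|<d$, and let $P$ be the restriction to these sites.
The matrix $K_a$ vanishes outside the block $0<n,m<d$. This block, which we call
$K$, is invertible, as it has $\hat v_d$ on its antidiagonal and zeros below it.

Define a real symmetric operator $\Lambda$ in $\mathcal E$ as follows. It acts as
$(2K)^{-1}$ on the sites $0<n<d$, and as zero on the site $0$ if $a=0$. For
$E\notin\R$, let
\begin{equation*}
F=PGP-\Lambda:\ \mathcal E\to\mathcal E .
\end{equation*}
If $a=1$, then $PGP$ is a corner of the matrix $(T_+-E)^{-1}$. If $a=0$, such a
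corner is the Schur complement of the entry $g$ in $PGP$. In both cases,
definition~\eqref{def:Delta} gives
\begin{equation}\label{eq:detF}
\hat\Delta_{ab}=\det(-2K)\,\det F .
\end{equation}

Let $w$ be an odd solution. By~\eqref{eq:AK}, $Aw\in\mathcal E$ and
$\Lambda Aw=\frac12P\Gamma w$. So
\begin{equation*}
FAw=\tfrac12P\,(2GAw-\Gamma w).
\end{equation*}
For $w=o$, this gives $FAo=\frac12Pef$. Now let $u$ be a real holomorphic basis
of $\mathcal S$, and let $w=u-Ru$. The sequences $u+Ru+\Gamma w=2u(|n|)$ belong
to $l^2$, and $T-E$ maps them to $2Aw$. Therefore $FAw=\frac12P(u+Ru)$.

Denote by $B$ the matrix of $B_{b/2}$ in the basis $u$. By step~1,
\begin{equation}\label{eq:pairings}
\langle Aw,u+Ru\rangle=2B,\quad \langle Ao,u+Ru\rangle=0,\quad
\langle Aw,e\rangle=0,\quad \langle Ao,e\rangle=I .
\end{equation}
Let $Z$ be the $d\times d$ matrix with the columns $Aw$ and $Ao$, written in a
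real orthonormal basis of $\mathcal E$. It is real and holomorphic, and
by~\eqref{eq:pairings} it is invertible for all $E\in\mathcal D$. The formulas
above show that $Z^tFZ=B\oplus\frac12f$. Together with~\eqref{eq:detF}, this
yields
\begin{equation*}
\kappa_{ab}=2^{-\omega}\,\det(-2K)\,\det B\,(\det Z)^{-2}.
\end{equation*}
This function is holomorphic, real and nonzero on $\mathcal D$. As $K$ does not
depend on $b$, the product of the four $\kappa_{ab}$ is positive
by~\eqref{eq:signs}.\qed

\subsection{Proof of Proposition~\ref{pro:kappa} for analytic potentials}
\label{ss:limit}
The number $r$ is the same for $v$ and $v^{(N)}$, so $r=\omega$. Let
$\kappa^{(N)}$ be the ratio $\kappa_{ab}$ for $v^{(N)}$. The Hankel matrices
converge in the trace norm. So, by~\eqref{def:Delta} and~\eqref{def:f},
$\kappa^{(N)}\to\kappa_{ab}\ne0$ in $\mathcal D\setminus\R$.

By~\eqref{eq:Herglotz}, one has $\|f^{\pm1}\|\le C/|\ve|$. Furthermore,
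$|g^{\pm1}|\le C/|\ve|$ and $|D^{\pm1}|\le\exp(2\|K_a\|_1/|\ve|)$. These bounds
are uniform in $N$. Hence the harmonic functions $\ln|\kappa^{(N)}|$ are bounded
by $C/|\ve|$. On a smaller closed disc $|E-E_0|\le\rho$, their gradients are then
bounded by $C/\ve^2$.

On the boundary of this disc, $|(E-E_0)^2-\rho^2|=2\rho|\ve|$. By the maximum
principle, the holomorphic functions
\begin{equation*}
\big((E-E_0)^2-\rho^2\big)^2\,(\kappa^{(N)})'/\kappa^{(N)}
\end{equation*}
are uniformly bounded in the disc. So $\kappa^{(N)}$ and $1/\kappa^{(N)}$ are
locally uniformly bounded inside it. By Vitali's theorem, $\kappa^{(N)}$
converges there to a real holomorphic function without zeros. The sign of the
product is preserved in the limit.\qed

\subsection{Proof of Corollary~\ref{cor:II}}
The spectrum lies in the segment $[\min v-2,\max v+2]$. For $E$ in this segment,
the maps $m\mapsto E-v(x+iy)-1/m$ send the disc $\{|m|\ge1\}$ of the Riemann
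sphere strictly into itself. So there is a periodic function $m$, holomorphic
near the line $\R+iy$, such that $|m|>1$ and $m(z+h)=E-v(z)-1/m(z)$. One has
$L(E,y)=\int_0^1\ln|m(x+iy)|\,dx$, and the same formula holds for nearby $y$.
Thus the slope at $y$ is $2\pi$ times the absolute value of the winding number of
$m$. As $|E-v|>2>|1/m|$, this winding number equals that of $E-v$. Hence
$\bar\omega\le2$ on $\Sigma$, and Theorem~\ref{th:II} applies.\qed

\section{Duality of the determinants}\label{sec:dual}
\subsection{The logarithmic derivative}
\begin{lemma}\label{le:trace}
Let $T$ and $\Delta$ be as in~\eqref{def:Delta}, and let $G=(T-E)^{-1}$. Then
\begin{equation*}
(\ln\Delta)'=\sum_{n\in\LL_a}G(n,-n).
\end{equation*}
\end{lemma}
\begin{proof}
Let $G_\pm=(T_\pm-E)^{-1}$. As $D$ is the perturbation determinant of the pair
$T_+$, $T_-$, one has $(\ln D)'=\tr(G_+-G_-)$. For $n>0$,
\begin{equation*}
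G(n,n)-G(n,-n)=G_-(n,n).
\end{equation*}
If $a=1$, then also $G(n,n)+G(n,-n)=G_+(n,n)$, and the statement follows.

If $a=0$, the Schur complement formula gives
\begin{equation*}
G(n,n)+G(n,-n)=G_+(n,n)+2G(n,0)^2/g .
\end{equation*}
So the sum in the lemma equals $\tr(G_+-G_-)+g^{-1}\sum_{n\in\Z}G(n,0)^2$. It
remains to note that $\sum_nG(n,0)^2=g'$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:dual}}\label{ss:Weyl}
For $j,k\in\Z$, we define unitary operators in $l^2(\LL_a)$ by
\begin{equation*}
(U_{j,k}u)(n)=e^{2\pi ik(\theta+h(n-j/2))}\,u(n-j).
\end{equation*}
For all $a$ and $\theta$, they obey the same rule
\begin{equation}\label{eq:Weyl}
U_{j,k}\,U_{l,m}=e^{i\pi h(kl-jm)}\,U_{j+l,\,k+m}.
\end{equation}
The substitution $(j,k)\mapsto(-k,j)$ preserves this rule. It transforms
$H_\theta=U_{1,0}+U_{-1,0}+\sum_k\hat v_kU_{0,k}$ into $\hat H_\theta$. So, for
large $|E|$, the Neumann series gives
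\begin{equation*}
(H_\theta-E)^{-1}=\sum_{j,k}c_{jk}U_{j,k},\qquad
(\hat H_\theta-E)^{-1}=\sum_{j,k}c_{jk}U_{-k,j},
\end{equation*}
with the same summable coefficients $c_{jk}(E)$. They depend neither on $a$ nor
on $\theta$.

Let $\theta=b/2$. The entry $U_{j,k}(n,-n)$ is nonzero only for $n=j/2$. This
point belongs to $\LL_a$ if and only if $j\equiv a\pmod2$, and then the entry
equals $(-1)^{bk}$. By Lemma~\ref{le:trace},
\begin{equation*}
(\ln\Delta_{ab})'=\sum_{j\equiv a}\ \sum_k(-1)^{bk}c_{jk},\qquad
(\ln\hat\Delta_{ab})'=\sum_{k\equiv a}\ \sum_j(-1)^{bj}c_{jk}.
\end{equation*}
Furthermore, for all $j$ and $k$,
\begin{equation*}
(-1)^{bj}\,\mathbf 1_{k\equiv a}
=\frac12\sum_{p,q\in\{0,1\}}(-1)^{aq+bp}\,(-1)^{qk}\,\mathbf 1_{j\equiv p}.
\end{equation*}
So the two sides of~\eqref{eq:dual} have equal derivatives for large $|E|$, and
hence in $\C_+$. As $E\to i\infty$, both sides equal $\ln(-1/E)+o(1)$ if $a=0$,
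and $o(1)$ if $a=1$. Thus they coincide.\qed

\subsection{Proof of Theorem~\ref{th:arg}}
For $E\in\C_+$, let $\psi$ be the solution of $H_{pq}\psi=E\psi$ that is square
summable at $+\infty$. Then $R\psi$ is square summable at $-\infty$. For
$H_{0q}$ one has $K=0$, and for $H_{1q}$ the operator $K$ is the projection onto
$\delta_{1/2}$. So~\eqref{def:Delta} becomes
\begin{equation*}
\Delta_{0q}=\frac{\psi(0)}{\psi(1)-\psi(-1)},\qquad
\Delta_{1q}=\frac{\psi(-1/2)+\psi(1/2)}{\psi(-1/2)-\psi(1/2)}.
\end{equation*}
In $\C_+$, the argument of the first function lies in $(0,\pi)$, and that of the
second lies in $(-\pi,0)$.

By section~\ref{ss:Kotani}, $\psi$ continues holomorphically across $J$. For
$E\in J$, the solution $R\psi$ is proportional to $\bar\psi$ and is independent
of $\psi$. Multiplying $\psi$ by a constant, we can assume that $R\psi=\bar\psi$.
Then both fractions are finite, nonzero and purely imaginary. Thus the functions
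$\ln\Delta_{pq}$ continue across $J$, and there
\begin{equation*}
\arg\Delta_{0q}=\pi/2,\qquad \arg\Delta_{1q}=-\pi/2 .
\end{equation*}
Substituting these values into~\eqref{eq:dual}, we obtain $\pi$ for
$(a,b)=(0,1)$ and $0$ in the three other cases.\qed

\subsection{Proof of Lemma~\ref{le:weights}}\label{ss:weights}
By section~\ref{ss:Avila}, the cocycle for the potential $v(\cdot+iy)$ is
uniformly hyperbolic for all $E$ in a disc $\mathcal D$. This remains true for
nearby $y$. So $H_{\theta+iy}-E$ is invertible in $l^2(\Z)$. Its Green's function
decays exponentially away from the diagonal, is analytic in $\theta$, and is
covariant under the shifts. Expanding it in a Fourier series in $\theta$, we get
\begin{equation*}
(H_{\theta+iy}-E)^{-1}=\sum_{j,k}c_{jk}U_{j,k}
\end{equation*}
with summable coefficients that do not depend on $\theta$. As this holds for all
$\theta$, the series inverts
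$U_{1,0}+U_{-1,0}+\sum_k\hat v_ke^{-\eta k}U_{0,k}-E$ formally, by virtue of the
rule~\eqref{eq:Weyl} alone. We can therefore make the substitution
$(j,k)\mapsto(-k,j)$ on either lattice. It shows that
\begin{equation*}
U_{0,1}+U_{0,-1}+\sum_k\hat v_ke^{-\eta k}U_{-k,0}-E
=e^{\eta n}(\hat H_\theta-E)\,e^{-\eta n}
\end{equation*}
is invertible in $l^2(\LL_a)$. This is the statement of the lemma.\qed

\section{Known facts on quasiperiodic operators}\label{sec:known}
In this section, $h$ is irrational.

\subsection{The spectrum}
The operators $H_\theta$ and $\hat H_\theta$ have the same spectrum $\Sigma$ for
every $\theta$ and on both lattices. Indeed, they represent one element of the
irrational rotation algebra, which is simple. The set $\Sigma$ has no isolated
points, and $L>0$ outside it. See~\cite{AS,CEY}.

\subsection{Kotani's theorem}\label{ss:Kotani}
Let $L=0$ almost everywhere on an open interval $J$. For $E\in\C_+$, let
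$\psi_\pm$ be the solutions of $H_\theta\psi=E\psi$ that are square summable at
$\pm\infty$, normalized by $\psi_\pm(0)=1$. Then they continue holomorphically
across $J$. For $E\in J$, they are linearly independent and
$\psi_-=\overline{\psi_+}$.

For almost every $\theta$, this is proved in~\cite{Ko,Si}. It extends to every
$\theta$ by Montel's theorem, cf.~\cite{AJ}. Indeed, the continuations of
$-\psi_+(1)$ map $\C\setminus(\R\setminus J)$ into $\C_+$, and they depend
continuously on $\theta$ for nonreal $E$.

\subsection{Positive Lyapunov exponent}\label{ss:GJY}
Let $v$ be analytic and nonconstant. Then $L$ is continuous~\cite{BJ}. By
\cite[Theorem~1.1]{GJY3}, the intersection of $\Sigma$ with the closure of the
set $\{L>0\}$ is empty or is a Cantor set. So $L=0$ on every open interval
contained in $\Sigma$.

\subsection{Complex phases}\label{ss:Avila}
Let $v$ be analytic. By~\cite{Av}, the function $y\mapsto L(E,y)$ is convex and
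piecewise linear, with slopes in $2\pi\Z$. If it is positive and affine near some
$y$, then the cocycle for the potential $v(\cdot+iy)$ is uniformly hyperbolic.
Uniform hyperbolicity and the value of the slope persist under small changes of
$E\in\C$, of $y$, and of $v$ in the analytic topology.

\subsection{The multiplicative Jensen formula}
Let $v$ be a real trigonometric polynomial of degree $d$, and let $E$ be real.
The Lyapunov exponents of the equation $\hat H_\theta u=Eu$ have the form
$\pm\gamma_1,\dots,\pm\gamma_d$ with $\gamma_i\ge0$. By~\cite{GJYZ},
\begin{equation}\label{eq:Jensen}
L(E,y)=L(E)+\sum_{i=1}^d\max\{2\pi|y|-\gamma_i,\,0\}.
\end{equation}

\end{document}
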